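\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\I}{\mathrm I}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\mmse}{\operatorname{mmse}}
\newcommand{\ba}{\operatorname{bar}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Moments and tails of polynomials in log-concave vectors\\ with dependent coordinates}
\author{Claude}
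\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the $p$th moment of a polynomial of any degree in an arbitrary log-concave random vector by the moments of the decoupled chaoses built from its mean derivatives. The only loss is a power of $\log p$, and the constants depend on the degree alone. Up to that factor, this is the estimate which the optimal concentration conjecture of Lata{\l}a and Wojtaszczyk predicts for polynomials. We deduce a deterministic bound in terms of partition norms, tail estimates with optimal exponents, two-sided bounds for sums of independent log-concave vectors, and a version for $L_q$-valued polynomials with $q$ even.

\noindent\textbf{\textit{Keywords:}} Random chaoses; Decoupling; Tail and moment estimates; Log-concave vectors\\
\textbf{\textit{AMS MSC 2020:}} 60E15, 52A23
\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^n$ and let $f$ be a polynomial of degree at most $d$. We ask how large the moments $\|f(X)-\E f(X)\|_p$ are. A useful answer should be free of the dimension. It should also follow the growth in $p$ closely, since this growth determines the tails of $f(X)$.

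We first recall what is known for independent symmetric coordinates with log-concave tails. For real multilinear forms, two-sided bounds were found for $d=1$ in \cite{GK}, for $d=2$ in \cite{L99}, for $d=3$ in \cite{AL}, and recently for all $d$ in \cite{M26}. Gaussian polynomials were treated in \cite{L06,AW}. For vector coefficients, Meller \cite{M} obtained upper bounds for $L_q$-valued chaoses of order two and asked whether his lower bound is sharp in general Banach spaces. Zhao \cite{Z1} has shown that it is. The corresponding Gaussian conjectures are settled in \cite{BMM,Z1}. These results concern forms in independent vectors. Other chaoses are reduced to such forms by decoupling \cite{K,PM}, which relies on the independence of the coordinates.

Much less is known without independence. The natural class here consists of log-concave vectors. Let $Z_p(X)$ be the convex body with support function $\theta\mapsto\|\langle\theta,X\rangle\|_p$. Lata{\l}a and Wojtaszczyk \cite{LW} conjectured that for symmetric log-concave $X$ and $p\ge2$,
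\begin{equation}\label{LW}
\Pro(X\in A)\ge 1/2\quad\Longrightarrow\quad \Pro(X\in A+CZ_p(X))\ge 1-e^{-p}.
\end{equation}
By Taylor's formula and induction on the degree, this would give a decoupling inequality for all polynomials in $X$. Lata{\l}a and Nayar \cite{LN} proved \eqref{LW} with $C$ replaced by a power of $n$.

There has been recent dimension-free progress in three directions. The case of bounded $p$ amounts to the Kannan--Lov\'asz--Simonovits conjecture, which is now a theorem \cite{BKL,BaK}. For an isotropic vector it bounds our moments by $C(d)\sum_k p^k|\E\nabla^kf(X)|$, so it does not see the Gaussian rate $\sqrt p$. For subgaussian log-concave vectors, the logarithmic Sobolev inequality of \cite{OAI} together with \cite{AW} gives the Gaussian estimate. This assumption already excludes exponential variables. Finally, norms and other convex functions of $X$ are studied in \cite{Zh,Z2,BM}, but polynomials are rarely convex.

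We prove the decoupling inequality for \emph{every} log-concave vector and \emph{every} degree, up to a power of $\log p$. As far as we know, this is the first dimension-free estimate in this generality that captures the Gaussian regime and each of the heavier ones, up to logarithms. We are not able to remove the logarithmic factor, and we do not prove \eqref{LW}.

The main tool is a property of optimal transport. Suppose that $x\mapsto x+v(x)$ is the Brenier map from the law of $X$ to its restriction to a set of measure $e^{-p}$. Once $X$ has been observed with Gaussian noise, an amount $O(p)$ of further information determines $v(X)$ up to an error $O(\sqrt p)$. So $X$ can be resampled many times while $v(X)$ hardly moves. After $O(\log p)$ steps, the new point and the displacement look independent to any polynomial of bounded degree.

Section \ref{s2} contains the notation and the results. Section \ref{s3} reduces the problem to the construction of a coupling. The property of optimal transport described above is proved in Section \ref{s4}. In Section \ref{s5} we study the resampling, and in Section \ref{s6} we construct the coupling. The main theorems are proved in Section \ref{s7}. Quoted results are stated in the Appendix, which is followed by a glossary.

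\section{Notation, convention and main results}\label{s2}

Throughout, $G,G',G_1,\dots$ are standard Gaussian vectors, independent of each other and of all vectors introduced before them. The letters $C,c$ denote positive numerical constants and $C(d),c(d)$ denote constants depending only on $d$. They may change from line to line. We write $a\lesssim b$ for $a\le Cb$ and $a\lesssim^d b$ for $a\le C(d)b$. We always assume $p\ge2$ and put
\[L=\log(ep).\]
The symbol $|\cdot|$ is the Euclidean norm of a vector or the Hilbert--Schmidt norm of a tensor. A $k$-tensor $A$ is identified with the form $A(x_1,\dots,x_k)$. We write $\|\cdot\|_{Z_p(X)}$ for the norm with unit ball $Z_p(X)$.

A vector is \emph{log-concave} if it has a log-concave density on some affine subspace. It is \emph{isotropic} if it is centered with identity covariance. Its independent copies are $X_1,X_2,\dots$. For a polynomial $f$ we set
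\[A_k=\E\nabla^kf(X),\qquad \cT f(w)=\E f(X+w)=\E f(X)+\sum_{k\ge1}\frac{1}{k!}A_k(w,\dots,w).\]
The operator $\cT-\Id$ lowers the degree, so $\cT$ is invertible on polynomials of degree at most $d$.

We begin with two elementary lower bounds.

\begin{proposition}\label{lower}
(i) If $U_1,\dots,U_k$ are independent and $h_i\in Z_p(U_i)$, then for any $k$-tensor $A$,
\[|A(h_1,\dots,h_k)|\le\|A(U_1,\dots,U_k)\|_p.\]
(ii) If $X$ is a sum of $d$ i.i.d.\ centered log-concave vectors and $f$ has degree $k\le d$, then
\[\|A_k(X_1,\dots,X_k)\|_p\le(2d)^k\|f(X)-\E f(X)\|_p.\]
\end{proposition}
\begin{proof}
For (i), apply $|\langle\theta,h_i\rangle|^p\le\E|\langle\theta,U_i\rangle|^p$ to each argument in turn. For (ii), write $X=U_1+\dots+U_d$ and let $\E_i$ denote integration over $U_i$. The operator $\prod_{i\le k}(\Id-\E_i)\prod_{i>k}\E_i$ has norm at most $2^k$ in $L_p$ and maps $f(X)-\E f(X)$ to $A_k(U_1,\dots,U_k)$. It remains to expand each $X_i$ into its $d$ summands.
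\end{proof}

The following theorem is the main result of the paper.

\begin{theorem}\label{main}
Let $X$ be a centered log-concave vector in $\R^n$ and let $f$ be a polynomial of degree at most $d$. Then for any $p\ge2$,
\begin{equation}\label{eqmain}
\|f(X)-\E f(X)\|_p\lesssim^d L^{5d^2}\sum_{k=1}^d\|A_k(X_1,\dots,X_k)\|_p.
\end{equation}
\end{theorem}

We made no attempt to optimize the power of $L$. Inequality \eqref{eqmain} cannot be reversed in general. If $X$ is isotropic and uniform on a Euclidean ball, then $\Var|X|^2\le4$, while $\E\langle X_1,X_2\rangle^2=n$. It can be reversed, up to logarithms, for convolution powers.

\begin{corollary}\label{twosided}
If $X$ is a sum of $d$ i.i.d.\ centered log-concave vectors, then in addition to \eqref{eqmain},
\[\sum_{k=1}^d\|A_k(X_1,\dots,X_k)\|_p\lesssim^d L^{5d^3}\|f(X)-\E f(X)\|_p.\]
\end{corollary}
\begin{proof}
Let $k$ be the degree of $f$ and define $f_k$ by $\cT f_k(w)=A_k(w,\dots,w)/k!$. Proposition \ref{lower}(ii) bounds the $k$th term, and then Theorem \ref{main} gives $\|f_k(X)\|_p\lesssim^dL^{5d^2}\|f(X)-\E f(X)\|_p$. The polynomial $f-f_k$ has smaller degree and the same tensors $A_1,\dots,A_{k-1}$, so we can iterate.
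\end{proof}

We now turn to deterministic bounds. For a $k$-tensor $A=(a_{\mathbf i})$ and a partition $\cP$ of $\{1,\dots,k\}$, let
\[\|A\|_{\cP}=\sup\Big\{\sum_{\mathbf i}a_{\mathbf i}\prod_{I\in\cP}x^I_{\mathbf i_I}:\ |x^I|\le1\text{ for all }I\in\cP\Big\}.\]
Let $\|A\|_{\cP,X,p}$ be the supremum of the same sum under the constraints
\[x^I\in Z_p(X)+\sqrt pB_2^n\ \text{ if }|I|=1,\qquad |x^I|\le\sqrt p\ \text{ if }|I|\ge2.\]

\begin{theorem}\label{det}
Let $X$ be isotropic and log-concave and let $f$ have degree at most $d$. Then for any $p\ge2$,
\[\|f(X)-\E f(X)\|_p\lesssim^dL^{8d^2}\sum_{k=1}^d\sum_{\cP}\|A_k\|_{\cP,X,p},\]
where the inner sum is over the partitions of $\{1,\dots,k\}$.
\end{theorem}

Thus the law of $X$ enters only through the mean derivatives and the moments of linear forms. In particular, bounds on linear forms yield tail estimates for all polynomials.

\begin{corollary}\label{tail}
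In the setting of Theorem \ref{det}, suppose that $\alpha\in[1,2]$, $b\ge1$ and $\|\langle\theta,X\rangle\|_r\le br^{1/\alpha}|\theta|$ for all $\theta$ and $r\ge2$. (This always holds with $\alpha=1$ and $b=C$.) Let $s(\cP)$ be the number of one-element blocks of $\cP$, and for $t>0$ put
\[\beta(\cP)=\frac{s(\cP)}\alpha+\frac{|\cP|-s(\cP)}2,\qquad
\eta=\min_{k,\cP}\Big(\frac{t}{b^{s(\cP)}\|A_k\|_{\cP}}\Big)^{1/\beta(\cP)}.\]
Then
\[\Pro(|f(X)-\E f(X)|\ge t)\le C\exp\Big(-\frac{c(d)\,\eta}{\log^{16d^2}(e+\eta)}\Big).\]
\end{corollary}
\begin{proof}
We have $\|A_k\|_{\cP,X,p}\le(2b)^{s(\cP)}p^{\beta(\cP)}\|A_k\|_\cP$ and $\beta(\cP)\ge1/2$. Take $p=c(d)\eta/\log^{16d^2}(e+\eta)$. If $p<2$, there is nothing to prove. Otherwise Theorem \ref{det} gives $\|f(X)-\E f(X)\|_p\le t/e$, and we apply Chebyshev's inequality.
\end{proof}

\begin{remark}
None of the exponents $\beta(\cP)$ can be lowered. Let $X$ have independent symmetric Weibull coordinates with shape $\alpha$. Using disjoint sets of coordinates, assign a single coordinate to each one-element block of $\cP$. To every other block $I$ assign a normalized sum of $m$ products of $|I|$ coordinates. As $m\to\infty$, the $p$th moment of the product of these factors becomes of order $p^{\beta(\cP)}$. The only partition norms that do not vanish in the limit have exponent at most $\beta(\cP)$.
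\end{remark}

The scalar theorem also has a vector-valued consequence.

\begin{corollary}\label{Lq}
Let $q$ be an even integer. Then \eqref{eqmain} holds for polynomials with coefficients in $L_q$, with the constant and the power of $L$ depending only on $d$ and $q$.
\end{corollary}

\section{Reduction to the existence of a certain coupling}\label{s3}

From now on $\mu$ is the law of $X$. The next lemma is the usual passage from concentration of sets to polynomials, in the spirit of \cite{AW}. Note that it requires an event of positive probability only.

\begin{lemma}\label{red}
Let $Q$ be a polynomial of degree at most $d$, let $\cB\subset\R^n$ be compact, and let $a\ge0$, $\lambda\ge1$. Put
\[M(x)=\sum_{k=1}^d\sup_{h\in\cB}|\nabla^kQ(x)(h,\dots,h)|.\]
Suppose that for every probability measure $\nu\le e^p\mu$ there are random vectors $X'\sim\nu$ and $h$ such that
\begin{equation}\label{goal}
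\Pro\big(h\in\lambda\cB,\ Q(X'-h)\le\E Q(X)+a\big)>0.
\end{equation}
Then $\Pro\big(Q(X)>\E Q(X)+a+e\lambda^d\|M(X)\|_p\big)<2e^{-p}$.
\end{lemma}
\begin{proof}
Otherwise, by Chebyshev's inequality, the set
\[S=\{Q>\E Q(X)+a+e\lambda^d\|M(X)\|_p\}\cap\{M\le e\|M(X)\|_p\}\]
has measure at least $e^{-p}$. Take $\nu=\mu(\,\cdot\,|S)$. For $x\in S$ and $h\in\lambda\cB$, Taylor's formula gives $Q(x-h)\ge Q(x)-\lambda^dM(x)>\E Q(X)+a$. This contradicts \eqref{goal}.
\end{proof}

\section{Information carried by an optimal transport map}\label{s4}

We write $H(\cdot|\cdot)$ for relative entropy, $\I(\cdot\,;\cdot)$ for mutual information, $W_2$ for the quadratic Wasserstein distance, and
\[\mmse(\xi|\eta)=\E|\xi-\E[\xi|\eta]|^2.\]
A measure is \emph{$\lambda$-strongly log-concave} if it has a density $e^{-V}$ with $V-\lambda|x|^2/2$ convex.

Our starting point is a stability property of Talagrand's transport inequality. Related results for the Gaussian measure were obtained with the F\"ollmer process in \cite{ELS,Mi}. We use a single noisy observation instead.

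\begin{lemma}\label{stab}
Let $\mu$ be $1$-strongly log-concave and $X\sim\mu$. Let $\psi-|x|^2/4$ be convex, and suppose that $Y=\nabla\psi(X)$ is square integrable with law $\rho$, where $H(\rho|\mu)<\infty$. Put $w=Y-X$ and $\delta=H(\rho|\mu)-\frac12\E|w|^2$. Then
\[\mmse(w\,|\,Y+G)\le10\delta.\]
\end{lemma}
\begin{proof}
Let $\zeta=Y+G$, and let $\tilde\mu,\tilde\rho$ be the convolutions of $\mu,\rho$ with the law of $G$. Let $\mu_\zeta,\rho_\zeta$ have densities proportional to $e^{-|x-\zeta|^2/2}$ with respect to $\mu,\rho$. Then $\rho_\zeta$ is the law of $Y$ given $\zeta$, and by the chain rule
\[H(\rho|\mu)=H_1+H_2,\qquad H_1=H(\tilde\rho|\tilde\mu),\quad H_2=\E H(\rho_\zeta|\mu_\zeta).\]

We construct a second coupling of $\rho$ and $\mu$. Let $\zeta'$ be the image of $\zeta$ under the Brenier map from $\tilde\rho$ to $\tilde\mu$. Given $\zeta$, couple $Y$ optimally with $Y'\sim\mu_\zeta$, and couple $Y'$ optimally with $Y''\sim\mu_{\zeta'}$. Since $\zeta'\sim\tilde\mu$, we have $Y''\sim\mu$. Put
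\[u=\zeta-\zeta',\qquad\alpha=Y-Y',\qquad\beta=Y'-Y''.\]
The measure $\tilde\mu$ is $\frac12$-strongly log-concave and $\mu_\zeta$ is $2$-strongly log-concave. By Fact \ref{strong},
\[\E|u|^2\le4H_1,\qquad\E|\alpha|^2\le H_2,\qquad2\E|\beta|^2\le\E\langle u,\beta\rangle.\]
The first and the last inequality give $\E|\beta|^2+\E|\beta-u/2|^2\le\frac14\E|u|^2\le H_1$. Hence, by the parallelogram identity,
\begin{equation}\label{up}
\E|Y-Y''|^2=\E|\alpha+\beta|^2\le2H(\rho|\mu)-\E|\alpha-\beta|^2-2\E|\beta-u/2|^2.
\end{equation}

On the other hand,
\[\psi(Y'')\ge\psi(X)+\langle Y,Y''-X\rangle+\tfrac14|Y''-X|^2.\]
The variable $\psi(X)$ is integrable, because $\psi$ is convex and $X,\nabla\psi(X)\in L_2$. As $X$ and $Y''$ have the same law, we get
\begin{equation}\label{down}
\E|Y-Y''|^2-\E|w|^2=2\E\langle Y,X-Y''\rangle\ge\tfrac12\E|Y''-X|^2.
\end{equation}
Together, \eqref{up} and \eqref{down} yield
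\[\tfrac12\E|Y''-X|^2+\E|\alpha-\beta|^2+2\E|\beta-u/2|^2\le2\delta.\]
Finally, $w-u=(Y''-X)+(\alpha-\beta)+2(\beta-u/2)$, so $\E|w-u|^2\le(2+1+2)\cdot2\delta$ by the Cauchy--Schwarz inequality. The vector $u$ is a function of $\zeta$, and the assertion follows.
\end{proof}

After a Gaussian observation of $X$, the deficit $\delta$ of a Brenier map is controlled by the entropy of the target alone, however large the displacement is. This gives the key estimate of the paper.

\begin{proposition}\label{info}
Let $\mu$ have a log-concave density, let $\nu$ have a finite second moment, and let $H=H(\nu|\mu)<\infty$. Let $x\mapsto x+v(x)$ be the Brenier map from $\mu$ to $\nu$. For $\sigma>0$ put
\[z=X+\sigma G,\qquad y=v(X)+\sigma G'.\]
Then
\[\mmse(v(X)\,|\,z,y)\le80\sigma^2H,\qquad\I(X;y\,|\,z)\le80H.\]
\end{proposition}
\begin{proof}
By scaling we may take $\sigma=1/2$. Fix $0<s\le1/2$ and let $T_s(x)=x+sv(x)$. This map is injective, and it is the gradient of a function $\psi$ with $\psi-|x|^2/4$ convex. Let $\nu_s$ be the law of $T_s(X)$. By Theorem \ref{mccann}, $H(\nu_s|\mu)\le sH$.

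Put $z_1=X+G_1$ and let $\mu_{z_1}$ be the law of $X$ given $z_1$. It is $1$-strongly log-concave. The law of $(T_s(X),z_1)$ has density
\[(x,\xi)\mapsto\frac{d\nu_s}{d\mu}(x)\exp\Big(\frac{|\xi-x|^2-|\xi-T_s^{-1}x|^2}2\Big)\]
with respect to the law of $(X,z_1)$. The two laws have the same second marginal, so the chain rule gives
\[\E H\big((T_s)_\#\mu_{z_1}\,|\,\mu_{z_1}\big)=H(\nu_s|\mu)+\frac{s^2}2\E|v(X)|^2.\]
We apply Lemma \ref{stab} conditionally on $z_1$. The mean deficit equals $H(\nu_s|\mu)\le sH$. Therefore, with $z_2=T_s(X)+G_2$,
\begin{equation}\label{mm}
\mmse(v(X)\,|\,z_1,z_2)\le10H/s.
\end{equation}

Let $y_s=sv(X)+G'/2$. Take an independent centered Gaussian pair $(N_1,N_2)$ with covariances $\frac34\Id$, $\frac12\Id$ and cross-covariance $-\frac14\Id$. Then $(X,\,z+N_1,\,z+y_s+N_2)$ has the law of $(X,z_1,z_2)$. So \eqref{mm} remains true with $(z,y_s)$ in place of $(z_1,z_2)$. The error decreases as $s$ grows, and hence
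\[\mmse(v(X)\,|\,z,y_s)\le20H/s\qquad\text{for }0<s\le1.\]
The case $s=1$ is the first assertion. Theorem \ref{immse}, with the substitution $t=4s^2$, gives
\[\I(X;y\,|\,z)=\I(v(X);y\,|\,z)\le\frac12\int_0^1\frac{20H}s\,8s\,ds=80H.\qedhere\]
\end{proof}

\section{Resampling and comparison with a Gaussian vector}\label{s5}

In this section $X$ is isotropic and log-concave. Let $\mu_z$ be the law of $X$ given $z=X+\sigma G$. It is $\sigma^{-2}$-strongly log-concave. For $\sigma=1$, let $K$ be the Markov kernel which, started at $x$, draws $z=x+G$ and then a point from $\mu_z$. It is reversible with respect to $\mu$. We also use the processes $\cF_t,a_t,\Sigma_t,\tilde B_t$ of Theorem \ref{loc}.

The first lemma is known in various forms, see \cite{CCSW,KO}. We include the short proof.

\begin{lemma}\label{gap}
There is a numerical constant $\varrho<1$ such that
\[\|K^jF(X)-\E F(X)\|_2\le\varrho^j\|F(X)\|_2\]
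for all Hilbert space valued $F\in L_2(\mu)$, and $\E\Sigma_t\ge(1-\varrho)\Id$ for $t\le1$. Moreover,
\[W_2(K(x,\cdot),K(x',\cdot))\le|x-x'|.\]
\end{lemma}
\begin{proof}
Let $\sigma\ge1$, let $F$ be real, and put $g(z)=\int F\,d\mu_z$. Then $\nabla g=\sigma^{-2}\Cov_{\mu_z}(F,x)$, so $|\nabla g|^2\le\sigma^{-2}\Var_{\mu_z}F$. By Theorem \ref{kls} and tensorization, $z$ satisfies the Poincar\'e inequality with constant $C_0+\sigma^2$. Thus
\[\Var g(z)\le(1+C_0)\big(\Var F(X)-\Var g(z)\big),\]
that is, $\Var g(z)\le\varrho\Var F(X)$ with $\varrho=(1+C_0)/(2+C_0)$. The operator $K$ is the map $F\mapsto g$ followed by its adjoint, which proves the first claim. Linear $F$ give the second. Fact \ref{strong} shows that $W_2(\mu_z,\mu_{z'})\le|z-z'|$ when $\sigma=1$, and the third claim follows by using the same $G$ for $x$ and $x'$.
\end{proof}

Comparisons of $\E N(X)$ and $\E N(G)$ with a loss logarithmic in the dimension go back to \cite{EL,BiK}. We need the loss to depend only on the distance of the seminorm $N$ from a Euclidean one.

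\begin{lemma}\label{comp}
Let $N$ be a seminorm with $|\Gamma x|\le N(x)\le D|\Gamma x|$ for some matrix $\Gamma$ and $D\ge1$. Then
\[\E N(X)\lesssim\log(eD)\,\E N(G),\qquad\E N(G)\lesssim\log(eD)\,\E N(X).\]
\end{lemma}
\begin{proof}
Let $V_0,V_1,\dots$ be the stationary chain with kernel $K$, and let $z_i$ be the observation used between $V_i$ and $V_{i+1}$. Both $z_i-V_i$ and $z_i-V_{i+1}$ are standard Gaussian, so $\E N(V_0-V_j)\le2j\E N(G)$. By Jensen's inequality and Lemma \ref{gap},
\[\E N(V_0)\le2j\E N(G)+\E N(\E[V_j|V_0])\le2j\E N(G)+D\varrho^j|\Gamma|.\]
Since $|\Gamma|\lesssim\E N(G)$, it suffices to take $j$ of order $\log(eD)$.

For the second inequality consider $a_1=\int_0^1\Sigma_t\,d\tilde B_t$. The projection of $\E[a_1|\tilde B]$ onto the first Wiener chaos of $\tilde B$ is $\int_0^1(\E\Sigma_t)\,d\tilde B_t$. By Lemma \ref{gap}, this Gaussian vector has covariance at least $(1-\varrho)^2\Id$. Theorem \ref{pisier} and Jensen's inequality give
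\[\E N(G)\lesssim\log(eD)\|N(a_1)\|_2\le\log(eD)\|N(X)\|_2,\]
and $\|N(X)\|_2\lesssim\E N(X)$ by Theorem \ref{cw}.
\end{proof}

The next lemma turns Euclidean estimates into estimates in $Z_p(X)$.

\begin{lemma}\label{net}
Let $X$ take values in $\R^m$ and put $\ell=\log(em)$. Let $r=Y_1-Y_2-Y_3+Y_4$, where the $Y_i$ are arbitrarily dependent and each has law at most $e^p\mu$. Then
\[\E\|r\|_{Z_p(X)}\lesssim1+\ell p^{-1/2}\E|r|.\]
\end{lemma}
\begin{proof}
Let $\mathcal S$ be an $\eps$-separated subset of the polar body $Z_p(X)^\circ=\{\theta:\|\langle\theta,X\rangle\|_p\le1\}$ with $\lfloor e^p\rfloor+1$ points, and put $N(x)=\max_{\theta\in\mathcal S}|\langle\theta,x\rangle|$. Then $\E N(X)\le(2e^p)^{1/p}\le2e$. By John's theorem, Lemma \ref{comp} applies with $D\le\sqrt m$. Sudakov's minoration now gives $\eps\sqrt p\lesssim\E N(G)\lesssim\ell$.

Hence $Z_p(X)^\circ$ contains a $C\ell p^{-1/2}$-net $\mathcal S'$ of at most $e^p$ points, and
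\[\|r\|_{Z_p(X)}\le\max_{\theta\in\mathcal S'}|\langle\theta,r\rangle|+C\ell p^{-1/2}|r|.\]
Finally, $\E\max_{\theta\in\mathcal S'}|\langle\theta,Y_i\rangle|\le(e^p\cdot e^p)^{1/p}=e^2$ for each $i$.
\end{proof}

\begin{lemma}\label{contr}
Let $X$ take values in $\R^m$ and put $\ell=\log(em)$. There is $\sigma$ with $1\le\sigma\lesssim\ell$ such that for any random variable $U$ independent of $G$ jointly with $X$,
\[\I(U;X+\sigma G)\le\tfrac12\I(U;X)+1.\]
\end{lemma}
\begin{proof}
Take $t_0=c\ell^{-2}\le1/2$ with $c$ small. For $s\le t_0$ write $X-a_s=D_s+R_s$, where
\[D_s=X-a_{t_0}+\int_s^{t_0}\Sigma_t\mathbf 1_{\{\|\Sigma_t\|<2\}}\,d\tilde B_t,\qquad
R_s=\int_s^{t_0}\Sigma_t\mathbf 1_{\{\|\Sigma_t\|\ge2\}}\,d\tilde B_t.\]
By Theorem \ref{loc}, $\E|R_s|^2\le m\int_0^{t_0}t^{-2}e^{-c_0/t}dt\le1$. By Fact \ref{strong} applied given $\cF_{t_0}$, and the exponential martingale inequality,
\[\E[e^{\langle\theta,D_s\rangle}|\cF_s]\le\exp\Big(\frac{|\theta|^2}{2t_0}+2t_0|\theta|^2\Big)\le e^{|\theta|^2/t_0}.\]
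Apply the entropy inequality \eqref{dv} to the laws of $(X,B)$ given $(\cF_s,U)$ and given $\cF_s$, and optimize over $\theta$. This gives
\[\E\big|\E[D_s|\cF_s,U]\big|^2\le\frac4{t_0}\I(U;(X,B)\,|\,\cF_s)\le\frac4{t_0}\I(U;X).\]
Put $\sigma^{-2}=t_0/8$ and $z=X+\sigma G$. By Theorem \ref{immse},
\[\I(U;z)=\I(X;z)-\I(X;z|U)=\frac12\int_0^{t_0/8}\E\big|\E[X-a_s|\cF_s,U]\big|^2ds\le\frac{t_0}8\Big(\frac4{t_0}\I(U;X)+1\Big).\qedhere\]
\end{proof}

\section{Main Decomposition Lemma}\label{s6}

Let $X$ be isotropic and log-concave and fix a probability measure $\nu\le e^p\mu$, so that $H(\nu|\mu)\le p$. Let $T(x)=x+v(x)$ be the Brenier map from $\mu$ to $\nu$. Given $\sigma$, let $\mu_{z,y}$ be the law of $X$ given the pair $(z,y)$ of Proposition \ref{info}.

We define a second Markov kernel $\hat K$. Started at $x$, it draws $z=x+\sigma G$ and $y=v(x)+\sigma G'$, and then a point from $\mu_{z,y}$. It preserves $\mu$. Let $U_0,U_1,\dots$ be the stationary chain with this kernel, and let $(z_j,y_j)$ be the pair used between $U_j$ and $U_{j+1}$. The triples $(U_j,z_j,y_j)$ and $(U_{j+1},z_j,y_j)$ have the same law. So Proposition \ref{info} and the triangle inequality give
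\begin{equation}\label{vmove}
\|v(U_J)-v(U_0)\|_2\lesssim J\sigma\sqrt p.
\end{equation}
Thus $\hat K$ nearly preserves the displacement. It is also close to $K$, which mixes quickly.

\begin{lemma}\label{dec}
For any integer $J\ge1$ there are a random vector $X'\sim\nu$ and a stationary chain $V_0,\dots,V_J$ with kernel $K$ such that
\[X'=V_J+v(V_0)+r,\qquad\|v(V_0)\|_2\lesssim p,\qquad\|r\|_2\lesssim J\sqrt p.\]
Moreover, for any orthogonal projection $\Pi$ of rank $m\ge1$,
\[\E\|\Pi r\|_{Z_p(\Pi X)}\lesssim J\log(em).\]
\end{lemma}
\begin{proof}
Take $\sigma=1$ and put $\omega(x)=W_2(\hat K(x,\cdot),K(x,\cdot))$. By the convexity of $W_2^2$, Fact \ref{strong} and Proposition \ref{info},
\[\E\omega(X)^2\le\E W_2^2(\mu_{z,y},\mu_z)\le2\I(X;y\,|\,z)\le160p.\]
By Lemma \ref{gap}, $W_2(\hat K(x,\cdot),K(x',\cdot))\le\omega(x)+|x-x'|$. Let $V_0=U_0\sim\mu$, and at each step draw $(U_{j+1},V_{j+1})$ from an optimal coupling of $\hat K(U_j,\cdot)$ and $K(V_j,\cdot)$. The two sequences are then stationary chains with kernels $\hat K$ and $K$. By induction $\|U_J-V_J\|_2\le J\sqrt{160p}$.

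Put $X'=T(U_J)$. Then
\[r=(U_J-V_J)+(v(U_J)-v(U_0))=T(U_J)-V_J-T(U_0)+U_0.\]
The first expression and \eqref{vmove} bound $\|r\|_2$. The second allows us to apply Lemma \ref{net} to $\Pi X$. Finally, $\|v(V_0)\|_2=W_2(\mu,\nu)\lesssim p$ by Lemma \ref{w2}.
\end{proof}

The same chain gives \eqref{LW} with a loss depending on the dimension. We need this only in dimensions polynomial in $p$, so the exponent is of no importance here.

\begin{proposition}\label{finite}
If $X$ takes values in $\R^m$, then $\E\|v(X)\|_{Z_p(X)}\lesssim\log^3(em)$.
\end{proposition}
\begin{proof}
Put $\ell=\log(em)$, take $\sigma$ from Lemma \ref{contr}, and let $\I_j=\I(U_0;U_j)$. By data processing, the chain rule and Proposition \ref{info},
\[\I_{j+1}\le\I(U_0;z_j)+\I(U_0;y_j|z_j)\le\I(U_0;z_j)+\I(U_j;y_j|z_j)\le\I(U_0;z_j)+80p.\]
Theorem \ref{immse} gives $\I(U_0;z_0)\le m/2$. For $j\ge1$, Lemma \ref{contr} gives $\I(U_0;z_j)\le\frac12\I_j+1$. Hence $\I_J\lesssim p$ for some $J\lesssim\ell$.

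The conditional laws of $U_J$ and of $T(U_J)$ given $U_0$ have mean relative entropy at most $p+\I_J$ with respect to $\mu$. By Fact \ref{bary}, the vector $b=\E[v(U_J)|U_0]$ satisfies $\E\|b\|_{Z_p(X)}\lesssim1$. By Jensen's inequality, Lemma \ref{net} and \eqref{vmove},
\[\E\|v(U_0)-b\|_{Z_p(X)}\le\E\|v(U_0)-v(U_J)\|_{Z_p(X)}\lesssim1+\ell J\sigma\lesssim\ell^3.\qedhere\]
\end{proof}

\section{Proofs of the main results}\label{s7}

We will split $\R^n$ into a subspace of dimension polynomial in $p$ and its orthogonal complement, on which no single direction matters. The following lemma deals with the complement. We write $\Pi^\perp=\Id-\Pi$.

\begin{lemma}\label{slot}
Let $X$ be isotropic and log-concave. Let $\Theta$ be an $\R^n$-valued polynomial of degree at most $d-1$ in some log-concave vector, and put $N(x)=\|\langle x,\Theta\rangle\|_p$. Let $\Pi$ be an orthogonal projection with $\|\langle h,\Theta\rangle\|_2\le p^{-d-1}|h|$ for $h\in\ker\Pi$. Then $N\circ\Pi^\perp$ is $C(d)/p$-Lipschitz, and
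\[\|N(\Pi^\perp X)\|_p+\|N(\Pi^\perp G)\|_p+\E N(\Pi X)\lesssim^d1+L\,\E N(G),\qquad\E N(G)\lesssim^dL\,\E N(X).\]
\end{lemma}
\begin{proof}
By Theorem \ref{cw}, $\|\langle x,\Theta\rangle\|_2\le N(x)\le(Cp)^{d-1}\|\langle x,\Theta\rangle\|_2$. This gives the Lipschitz bound. It also shows that Lemma \ref{comp} applies to $N$, $N\circ\Pi$ and $N\circ\Pi^\perp$ with $\log(eD)\lesssim^dL$. By \eqref{expconc}, the $p$th moments of $N(\Pi^\perp X)$ and $N(\Pi^\perp G)$ exceed their means by at most $C(d)$. It remains to note that $\E N(\Pi G)$ and $\E N(\Pi^\perp G)$ are at most $\E N(G)$, by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Both sides of \eqref{eqmain} are invariant under linear changes of variables, so we may assume that $X$ is isotropic. The case $d=1$ is trivial. Let $d\ge2$ and assume the theorem for smaller degrees. Put
\[\mathcal N_p=\sum_{k=1}^d\|A_k(X_1,\dots,X_k)\|_p.\]
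If $\mathcal N_p=0$, then $f$ is constant. So we may assume that $\mathcal N_p=1$ and $\E f(X)=0$. In particular, $\sum_k|A_k|^2\le1$.

\emph{Step 1: splitting the polynomial.} The quadratic form $h\mapsto\sum_k|A_k(h,\cdot,\dots,\cdot)|^2$ has trace at most $1$. Hence there is a subspace $E$ of dimension $1\le m\le p^{2d+2}$ such that
\begin{equation}\label{small}
|A_k(h,\cdot,\dots,\cdot)|\le p^{-d-1}|h|\qquad\text{for }h\perp E,\ 1\le k\le d.
\end{equation}
Let $\Pi$ be the orthogonal projection onto $E$, and note that $\log(em)\lesssim^dL$. Define $f_1$ by $\cT f_1(w)=\cT f(\Pi w)$, and put $f_2=f-f_1$. The operator $\cT$ maps the polynomials of degree at most $d$ in $\Pi x$ onto themselves, so $f_1$ depends only on $\Pi x$. Both $f_1(X)$ and $f_2(X)$ are centered, and
\[\E\nabla^kf_1(X)=A_k(\Pi\,\cdot,\dots,\Pi\,\cdot).\]
By \eqref{small} and the symmetry of $A_k$,
\begin{equation}\label{Tf2}
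|\cT f_2(w)|=|\cT f(w)-\cT f(\Pi w)|\le p^{-d-1}\sum_{k=1}^d|w|^k.
\end{equation}
We will apply Lemma \ref{red} to $Q=f_1$ and $Q=f_2$ with
\[\cB=Z_p(\Pi X)+\sqrt p\,(B_2^n\cap E^\perp).\]

\emph{Step 2: the derivatives.} Let $Y_1,\dots,Y_k$ be independent, each distributed as one of $X$, $\Pi X$, $\Pi^\perp G$. We claim that
\begin{equation}\label{replace}
\|A_k(Y_1,\dots,Y_k)\|_p\lesssim^dL^{2k}.
\end{equation}
Indeed, let $N(x)=\|A_k(x,Y_2,\dots,Y_k)\|_p$. The $Y_i$ are centered with covariance at most $\Id$, so by \eqref{small} Lemma \ref{slot} applies. Together with $N(\Pi X)\le N(X)+N(\Pi^\perp X)$ it gives
\[\|N(Y_1)\|_p\lesssim^d1+L^2\|N(X)\|_p.\]
Replacing the arguments by copies of $X$ one at a time, we get \eqref{replace}.

Now let $W_1,W_2,\dots$ be independent copies of $W=\Pi X+\Pi^\perp G$. By Jensen's inequality and the Gaussian moment formula, $\cB\subset CZ_p(W)$. So Proposition \ref{lower}(i) shows that the function $M$ of Lemma \ref{red} satisfies
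\[\|M(X)\|_p\lesssim^d\sum_{k=1}^d\|\nabla^kQ(X)(W_1,\dots,W_k)\|_p.\]
Given the $W_i$, the variables on the right are polynomials in $X$ of degree at most $d-1$. The induction hypothesis, followed by \eqref{replace}, yields
\begin{equation}\label{M}
\|M(X)\|_p\lesssim^dL^{5(d-1)^2}\sum_{1\le k\le j\le d}\big\|(\E\nabla^jQ(X))(W_1,\dots,W_k,X_{k+1},\dots,X_j)\big\|_p\lesssim^dL^{5(d-1)^2+2d}.
\end{equation}

In the next two steps we fix $\nu\le e^p\mu$ and verify \eqref{goal} with $a=C(d)$ and $\lambda=C(d)L^3$. By Theorem \ref{cw}, every polynomial $\xi_0$ of degree at most $d$ in $X$ satisfies $\E\xi_0^4\le b(\E\xi_0^2)^2$ with $b=C(d)$. Let $\eps=\eps(d)$ be the corresponding constant of Lemma \ref{sign}.

\emph{Step 3: the polynomial $f_1$.} Apply Proposition \ref{finite} to the images of $\mu$ and $\nu$ under $\Pi$. We obtain $X'\sim\nu$ and $h\in E$ such that $\Pi X'-h$ has the law of $\Pi X$ and $\E\|h\|_{Z_p(\Pi X)}\lesssim^dL^3$. By Lemma \ref{sign}, $f_1(X'-h)\le2$ with probability at least $\eps$. By Markov's inequality, $h\notin\lambda\cB$ with probability less than $\eps$. This proves \eqref{goal}.

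\emph{Step 4: the polynomial $f_2$.} We use Lemma \ref{dec}, with $J$ to be chosen. Fix a numerical constant $C_1$ with $\Pro(|v(V_0)|>C_1p)\le1/4$. For $w\in\R^n$ let
\[F_w(x)=f_2(x+w)-\cT f_2(w)=\sum_{k=0}^d\frac1{k!}\big(\nabla^kf_2(x)-\E\nabla^kf_2(X)\big)(w,\dots,w).\]
Then $F_w(X)$ is centered. We have $|\E\nabla^kf_2(X)|\le2$ for all $k$. Theorem \ref{kls}, applied to the entries of $\nabla^kf_2$ by downward induction on $k$, and Theorem \ref{cw} give $\|\nabla^kf_2(X)\|_8\lesssim^d1$. Hence for $j\in\{1,2,4\}$,
\[F_w^j=\sum_{i=0}^{jd}\Phi_{j,i}(w,\dots,w),\]
where the $i$-tensor valued polynomials $\Phi_{j,i}$ do not depend on $w$ and satisfy $\|\Phi_{j,i}(X)\|_2\lesssim^d1$. Consequently,
\[\Delta(x):=\max_{j\in\{1,2,4\}}\ \sup_{|w|\le C_1p}\big|K^J(F_w^j)(x)-\E F_w^j(X)\big|\lesssim^dp^{4d}\sum_{j,i}\big|K^J\Phi_{j,i}(x)-\E\Phi_{j,i}(X)\big|.\]
By Lemma \ref{gap}, $\|\Delta(X)\|_2\lesssim^dp^{4d}\varrho^J$. So we may choose $J\lesssim^dL$ with $\Pro(\Delta(V_0)>\eps)\le1/4$.

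With probability at least $1/2$, both $|v(V_0)|\le C_1p$ and $\Delta(V_0)\le\eps$. Condition on such a value of $V_0$ and put $w=v(V_0)$. The conditional law of $V_J$ is $K^J(V_0,\cdot)$. Lemma \ref{sign}, with $\xi=F_w(V_J)$ and $\xi_0=F_w(X)$, shows that $F_w(V_J)\le2$ with conditional probability at least $\eps$. Moreover, $|\cT f_2(w)|\le C(d)$ by \eqref{Tf2}. Since $X'-r=V_J+v(V_0)$, we have proved that
\[\Pro\big(f_2(X'-r)\le C(d)\big)\ge\eps/2.\]
Lemma \ref{dec} also gives
\[\E\big(\|\Pi r\|_{Z_p(\Pi X)}+p^{-1/2}|\Pi^\perp r|\big)\lesssim^dL^2,\]
so $r\notin\lambda\cB$ with probability less than $\eps/2$. This proves \eqref{goal} with $h=r$.

\emph{Step 5: conclusion.} We combine Lemma \ref{red} with \eqref{M}, apply the same argument to $-f$, and undo the normalization. Since $5(d-1)^2+5d\le5d^2$, we get for every $p\ge2$
\begin{equation}\label{quant}
\Pro\big(|f(X)-\E f(X)|>C(d)L^{5d^2}\mathcal N_p\big)<8e^{-p}.
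\end{equation}
By \eqref{pz}, the variable $|f(X)-\E f(X)|$ is at least half of its $L_p$ norm with probability at least $8e^{-p'}$, where $p'=C(d)p$. We use \eqref{quant} with $p'$ in place of $p$, and note that $\mathcal N_{p'}\lesssim^d\mathcal N_p$ by Theorem \ref{cw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
We first show that for $\Theta$ and $N$ as in Lemma \ref{slot},
\begin{equation}\label{ws}
\|N(X)\|_p\lesssim^dL^3\Big(\sup_{x\in Z_p(X)}N(x)+\E N(G)\Big).
\end{equation}
We may assume that $\E|\Theta|^2=1$, so that $\E N(G)\ge c$. There is a projection $\Pi$ of rank at most $p^{2d+2}$ satisfying the assumption of that lemma. It bounds $\|N(\Pi^\perp X)\|_p$ and $\E N(\Pi X)$ by $C(d)L\,\E N(G)$.

By \eqref{pz}, the event $\{N(\Pi X)\ge\frac12\|N(\Pi X)\|_p\}$ has probability at least $e^{-Cp}$. Apply Proposition \ref{finite} to the law of $\Pi X$ conditioned on this event. Since $Z_{Cp}(\Pi X)\subset C'\,\Pi Z_p(X)$, we obtain
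\[\tfrac12\|N(\Pi X)\|_p\le\E N(\Pi X)+C(d)L^3\sup_{x\in Z_p(X)}N(\Pi x).\]
For $x\in Z_p(X)$ we have $|x|\lesssim p$, so $N(\Pi x)\le N(x)+C(d)$. This proves \eqref{ws}.

Applying \eqref{ws} to each argument of $A_k$ in turn gives
\[\|A_k(X_1,\dots,X_k)\|_p\lesssim^dL^{3k}\sum_{j=0}^k\ \sup_{x_1,\dots,x_j\in Z_p(X)}\|A_k(x_1,\dots,x_j,G_{j+1},\dots,G_k)\|_p.\]
By Theorem \ref{lat}, the sum is at most $C(d)\sum_\cP\|A_k\|_{\cP,X,p}$. We conclude by Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Lq}]
All constants here depend on $d$ and $q$. Assume that $\E f(X)=0$. Theorem \ref{main} with $p=q$, integrated over the underlying measure space, proves the claim for $p=q$. By Theorem \ref{cw} it then holds for all $p\le2q$.

For $p>2q$ we use induction on $d$. The function $F(x)=\|f(x)\|_{L_q}^q$ is a real polynomial of degree at most $dq$. By Theorem \ref{main} and Jensen's inequality,
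\[\|f(X)\|_p^q=\|F(X)\|_{p/q}\le\E F(X)+CL^{C}\sum_{k=1}^{dq}\|\nabla^kF(X)(X_1,\dots,X_k)\|_{p/q}.\]
Put $\mathcal M=\sum_{k=1}^d\|\nabla^kf(X)(X_1,\dots,X_k)\|_p$. By the Leibniz rule and H\"older's inequality, the last sum above is at most $C\sum_{j=1}^q\|f(X)\|_p^{q-j}\mathcal M^j$. Therefore
\[\|f(X)\|_p\le C\|f(X)\|_q+CL^C\mathcal M.\]
The first term has already been estimated. To the second we apply the induction hypothesis, conditionally on the $X_i$.
\end{proof}

\appendix
\section{Appendix}

Here we state the quoted results and prove three elementary facts. We also use the theorems of John and Sudakov \cite{P}, and the entropy inequality
\begin{equation}\label{dv}
\int F\,d\rho\le H(\rho|\mu)+\log\int e^F\,d\mu.
\end{equation}

\begin{theorem}[{\cite[Theorem 1.1]{BKL}; see also \cite{BaK}}]\label{kls}
There is a numerical constant $C_0$ such that $\Var F(X)\le C_0\E|\nabla F(X)|^2$ for all isotropic log-concave $X$ and locally Lipschitz $F\in L_2(\mu)$.
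\end{theorem}
By the Gromov--Milman theorem \cite{Le}, this implies that for $1$-Lipschitz $F$ and $r\ge1$,
\begin{equation}\label{expconc}
\|F(X)-\E F(X)\|_r\lesssim r.
\end{equation}

\begin{theorem}[{\cite[Theorem 7]{CW}}]\label{cw}
If $\xi$ is a polynomial of degree at most $d$ in a log-concave vector, with values in a normed space, then $\|\xi\|_r\le(Cr/s)^d\|\xi\|_s$ for $r\ge s\ge1$.
\end{theorem}
In particular, by the Paley--Zygmund inequality,
\begin{equation}\label{pz}
\Pro\big(\|\xi\|\ge\tfrac12\|\xi\|_p\big)\ge e^{-C(d)p}.
\end{equation}

\begin{theorem}[Brenier, McCann; see \cite{V}]\label{mccann}
Let $\mu$ have a log-concave density and let $\nu$ have a finite second moment. There is a convex function whose gradient $x+v(x)$ pushes $\mu$ to $\nu$, and $\int|v|^2d\mu=W_2^2(\mu,\nu)$. If $\nu_s$ is the image of $\mu$ under $x+sv(x)$, then $s\mapsto H(\nu_s|\mu)$ is convex on $[0,1]$. The first assertion holds for any $\mu$ with a density and a finite second moment.
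\end{theorem}

\begin{fact}[see \cite{Le,V}]\label{strong}
Let $\mu$ be $\lambda$-strongly log-concave, with barycenter $\ba\mu$. Then
\[\lambda W_2^2(\rho,\mu)\le2H(\rho|\mu),\qquad\int e^{\langle\theta,x-\ba\mu\rangle}d\mu\le e^{|\theta|^2/(2\lambda)},\qquad\Cov\mu\le\lambda^{-1}\Id.\]
The convolution of $\mu$ with the law of $G$ is $\lambda/(1+\lambda)$-strongly log-concave. If $\mu'$ has density proportional to $e^{\langle u,x\rangle}$ with respect to $\mu$, then the first inequality, used in both directions, gives
\[\lambda W_2^2(\mu',\mu)\le H(\mu'|\mu)+H(\mu|\mu')=\langle u,\ba\mu'-\ba\mu\rangle.\]
\end{fact}

\begin{theorem}[\cite{GSV}]\label{immse}
If $\xi\in L_2$ and $G$ is independent of $(\xi,\eta)$, then
\[\I(\xi;\sqrt t\,\xi+G\,|\,\eta)=\frac12\int_0^t\mmse(\xi\,|\,\eta,\sqrt s\,\xi+G)\,ds.\]
\end{theorem}

\begin{theorem}[Eldan's stochastic localization; see \cite{KL}, in particular Theorem 61]\label{loc}
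Let $X$ be isotropic and log-concave in $\R^m$ and let $B$ be an independent Brownian motion. Let $\cF_t$ be the filtration generated by $tX+B_t$, and put $a_t=\E[X|\cF_t]$, $\Sigma_t=\Cov(X|\cF_t)$. The law of $X$ given $\cF_t$ depends only on $tX+B_t$ and is $t$-strongly log-concave. There is an $\cF_t$-Brownian motion $\tilde B$ with $a_t=\int_0^t\Sigma_s\,d\tilde B_s$. For a numerical $c_0>0$, the operator norm of $\Sigma_t$ satisfies
\[\Pro(\|\Sigma_t\|\ge2)\le e^{-c_0/t}\qquad\text{for }0<t\le c_0/\log^2(em).\]
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.5]{P}}]\label{pisier}
If a finite-dimensional normed space $\mathcal X$ is $D$-isomorphic to a Hilbert space, then the projection onto the first Wiener chaos has norm at most $C\log(eD)$ on $L_2(\mathcal X)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{L06}}]\label{lat}
For any $k$-tensor $A$ and $p\ge2$, $\|A(G_1,\dots,G_k)\|_p$ is comparable to $\sum_\cP p^{|\cP|/2}\|A\|_\cP$, with constants depending only on $k$.
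\end{theorem}

\begin{fact}\label{bary}
If $X\sim\mu$ is isotropic and log-concave, then $\|\ba\rho\|_{Z_p(X)}\lesssim1+H(\rho|\mu)/p$.
\end{fact}
\begin{proof}
Let $\|\langle\theta,X\rangle\|_p\le1$. Expanding the exponential and using Theorem \ref{cw} for the powers above $p$, we get $\E e^{cp|\langle\theta,X\rangle|}\le e^{Cp}$. Now apply \eqref{dv}.
\end{proof}

\begin{lemma}\label{w2}
If $\mu$ is isotropic and log-concave and $\nu\le e^p\mu$, then $W_2(\mu,\nu)\lesssim p$.
\end{lemma}
\begin{proof}
Let $F$ be bounded and continuous and put $\hat F(x)=\inf_y(F(y)+|x-y|^2)$. Let $F_s$ be the $s$-quantile of $F$ under $\mu$, and let $g$ be the distance from the set $\{F\le F_s\}$. Since $g$ vanishes on a set of measure at least $s$, \eqref{expconc} gives $\E g(X)\lesssim\log(e/s)$. Using \eqref{expconc} again,
\[\int g^2d\nu\le e\|g(X)\|_{2p}^2\lesssim p^2+\log^2(e/s).\]
Now $\hat F\le F_s+g^2$. Integrating with respect to $\nu$ and over $s\in(0,1)$ yields $\int\hat F\,d\nu\le\int F\,d\mu+Cp^2$. The claim follows by Kantorovich duality.
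\end{proof}

\begin{lemma}\label{sign}
Let $b\ge1$ and $\eps=1/(512b)$. Suppose that $\E\xi_0=0$, $\E\xi_0^4\le b(\E\xi_0^2)^2$ and $|\E\xi^j-\E\xi_0^j|\le\eps$ for $j=1,2,4$. Then $\Pro(\xi\le2)\ge\eps$.
\end{lemma}
\begin{proof}
Put $s^2=\E\xi_0^2$. If $s\le1$, use Chebyshev's inequality. If $s>1$, then $s^2/2\le\E\xi^2\le2s^2$ and $\E\xi^4\le2bs^4$. H\"older's inequality gives $\E|\xi|\ge s/(4\sqrt b)$, so $\E\xi_-\ge s/(16\sqrt b)$. Hence $\Pro(\xi<0)\ge(\E\xi_-)^2/\E\xi^2\ge\eps$.
\end{proof}

\section{Glossary}
\begin{itemize}
\item $L=\log(ep)$; $\mu$ -- the law of $X$; $X_1,X_2,\dots$ -- independent copies of $X$,
\item $Z_p(X)$ -- the convex body with support function $\|\langle\cdot,X\rangle\|_p$,
\item $A_k=\E\nabla^kf(X)$ and $\cT f(w)=\E f(X+w)$,
\item $\|\cdot\|_\cP$, $\|\cdot\|_{\cP,X,p}$ -- the partition norms of Section \ref{s2},
\item $H$, $\I$, $\mmse$ -- relative entropy, mutual information, minimal mean square error,
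\item $T(x)=x+v(x)$ -- the Brenier map from $\mu$ to $\nu$,
\item $K$, $(V_j)$ -- resampling of $X$ given a noisy observation of $X$, and its chain,
\item $\hat K$, $(U_j)$ -- resampling given noisy observations of $X$ and $v(X)$, and its chain.
\end{itemize}

\end{document}
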